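\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Pin}[1]{{\mathbb P}^{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\title[Boundedness and gonality]{Boundedness and Gonality for Submanifolds of Codimension at Most the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that the curve sections of a smooth $n$-fold of degree $d$ in $\Pin{2n}$ have gonality at least $d/C(n)$. It follows that $n$-dimensional scrolls over threefolds in $\Pin{2n-1}$ and in $Q_{2n-1}$ have bounded degree. The same is proved for quadric bundles over surfaces.
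\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Ellingsrud and Peskine \cite{ep}, a smooth surface of large degree in $\Pin{4}$ is of general type. The same holds in codimension two in higher dimension \cite{boss} and for $n$-folds in $\Pin{2n-2}$ \cite{sc}. Other ambient varieties are treated in \cite{fo}, \cite{cd}, and some special classes of manifolds in \cite{it}. Since every $n$-fold embeds in $\Pin{2n+1}$, the largest projective space in which one can hope for boundedness theorems is $\Pin{2n}$; see \cite{at}.

For $4$-folds in $\Pin{7}$, Fania and Ottaviani singled out two difficult classes, the scrolls over threefolds and the quadric bundles over surfaces. For the second they obtained the following result, together with an analogue in every dimension.

\begin{theo}[Fania, Ottaviani \cite{fo}]
A smooth $4$-fold in $\Pin{7}$ which is a quadric bundle over a surface has degree at most $2963$, unless it lies on a $5$-fold of degree $8$.
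\end{theo}

Our main result is a boundedness theorem which holds in the whole range, with no assumption on the structure of the manifold. The degree of a divisor $D$ on an $n$-fold with hyperplane class $H$ is $D\cdot H^{n-1}$.

\begin{theo}\label{main}
For every $n\geq1$ there is a constant $C(n)$ with the following property. Let $X\subset\Pin{r}$ be a smooth irreducible $n$-fold of degree $d$, with $r\leq 2n$. Then
\begin{itemize}
\item[a)] $h^0(\cO_X(D))\leq C(n)$ for every divisor $D$ of degree at most $d$;
\item[b)] every linear pencil of divisors on $X$ has degree at least $d/C(n)$;
\item[c)] every smooth curve section of $X$ has gonality at least $d/C(n)$.
\end{itemize}
In particular the $n$-folds in $\Pin{2n}$ with curve sections of given gonality form finitely many families.
\end{theo}

Up to the value of the constant, c) extends M.~Noether's theorem on plane curves and Lazarsfeld's bound for complete intersection curves \cite{laz1}, in the range considered, to the curve sections of arbitrary submanifolds. The order of growth is sharp, since the gonality is at most $d$. So is the range, since general projections of rational normal scrolls to $\Pin{2n+1}$ are smooth and have rational curve sections.

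Next we bound the degree in both classes above, in every dimension, and also when the ambient variety is a smooth quadric. Part b) depends on Theorem \ref{main}.

\begin{theo}\label{fibr}
Let $n\geq3$ and let $M$ be $\Pin{2n-1}$ or $Q_{2n-1}$. The degree of a smooth $n$-fold $X\subset M$ is bounded in terms of $n$ in each of the following cases.
\begin{itemize}
\item[a)] For some rational $\tau\geq0$ the class $K_X+\tau H$ is pulled back by a morphism to a variety of dimension at most two. This includes quadric bundles over surfaces.
\item[b)] $n\geq4$ and $X$ is a scroll over a threefold, that is, $(X,H)=(\mathbb P(\cE),\cO(1))$ for a vector bundle $\cE$ on a smooth threefold.
\end{itemize}
\end{theo}

The same tools also extend to arbitrary submanifolds a result of Brotbek \cite{br} on complete intersections.

\begin{theo}\label{cot}
There is a constant $s(n)$ such that a smooth $n$-fold in $\Pin{2n}$ which lies on no hypersurface of degree at most $s(n)$ has big cotangent bundle.
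\end{theo}

We do not prove the expected boundedness of all $n$-folds not of general type, either in $\Pin{2n}$ or in $\Pin{2n-1}$. We also make no attempt to compute the constants.

Section 2 contains the notation and the preliminary results. Theorems \ref{main} and \ref{cot} are proved in Section 3. The idea is to choose equations of small degree for the graph of a rational function on $X$. The self-intersection formula then forces one of them to have bounded degree. In Section 4 we study $n$-folds in $M$ which lie on a variety of fixed degree, with arbitrary singularities. Theorem \ref{fibr} is deduced in Section 5.

\section{Notations and Preliminaries}

\subsection{Notation}
We work over $\C$, and use the following notation:

\smallskip
\noindent $X$, a smooth irreducible projective $n$-fold of degree $d$;\\
$H$, $K$, its hyperplane and canonical classes;\\
$N$, its normal bundle in the ambient projective space or quadric;\\
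$L=c_1(N)$ and $m_j=L^j\cdot H^{n-j}$.
\smallskip

Pull-backs of bundles and divisors are usually denoted by the same letter. A \emph{nef product} is a product of nef divisor classes, of the degree required by the formula in which it appears. In Sections 2 and 3 the constants implied by $O(\cdot)$ depend only on the dimension of the ambient space.

The bundle $N$ is globally generated. If $E$ is any globally generated bundle, its Chern classes are represented by effective cycles. Moreover a product $P$ of its Chern and Segre classes, of total degree $m$, satisfies
\begin{equation}\label{schur}
0\leq P\cdot W\cdot Y\leq c_1(E)^m\cdot W\cdot Y
\end{equation}
for every effective cycle $Y$ and nef product $W$ (\cite{dps}, Section 2). Here the Segre classes are the terms of $1/c(E^*)$.

For nef divisors $A,B,D$ and a nef product $W$ on an irreducible projective variety, the Hodge index theorem gives
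\begin{equation}\label{hodge}
(A^2\cdot W)(B\cdot D\cdot W)\leq 2\,(A\cdot B\cdot W)(A\cdot D\cdot W).
\end{equation}
Indeed, if $A^2\cdot W>0$ it suffices to apply the Cauchy--Schwarz inequality to the components of $B$ and $D$ orthogonal to $A$.

\begin{theo}[Siu; \cite{laz2}, Theorem 2.2.15]\label{siu}
Let $A,B$ be nef divisors on a projective variety of dimension $m$. If $A^m>mA^{m-1}\cdot B$, then $A-B$ is big.
\end{theo}

The next theorem refines a result of Chardin and Philippon \cite{cp}.

\begin{theo}[Walsh \cite{w}, Theorem 1.3]\label{walsh}
An irreducible variety $Y\subset\C^r$ of codimension $c$ is a component of the zero set of $c$ polynomials $f_1,\dots,f_c$ with $\prod\deg f_i=O(\deg Y)$.
\end{theo}

We need equations which are transversal along $Y$. A related refinement is studied in \cite{tyz}.

\begin{lemma}\label{eq}
In Theorem \ref{walsh} one may require that the differentials of the polynomials be independent at a general point of $Y$.
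\end{lemma}

\begin{proof}
Order the $f_i$ by increasing degree. Let $(R,\fm)$ be the local ring of $\C^r$ along $Y$. By B\'ezout's theorem $R/(f_1,\dots,f_c)$ has length $\ell=O(1)$, hence $\fm^\ell\subset(f_1,\dots,f_c)$.

Suppose we have found polynomials $g_1,\dots,g_{j-1}$ which are part of a regular system of parameters, with $\deg g_i=O(\deg f_i)$. The ring $\bar R=R/(g_1,\dots,g_{j-1})$ is regular of dimension $c-j+1$. If $f_1,\dots,f_j$ all belonged to $\bar\fm^{\ell+1}$, then Nakayama's lemma would give $\bar\fm^\ell\subset(f_{j+1},\dots,f_c)$, against Krull's theorem. So one of them has order between $1$ and $\ell$ in $\bar R$.

The derivations
$$f\longmapsto \frac{\partial(g_1,\dots,g_{j-1},f)}{\partial(x_{i_1},\dots,x_{i_j})}$$
generate the tangent sheaf of $\{g_1=\dots=g_{j-1}=0\}$ at a general point of $Y$, and they raise degrees by $O(\deg f_j)$. Given an element of finite order at least two in $\bar R$, one of these derivations lowers its order by exactly one. After fewer than $\ell$ steps we obtain a polynomial $g_j$ of order one and of degree $O(\deg f_j)$.
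\end{proof}

\subsection{Degeneracy loci}\label{loci}
Let $E$ be a globally generated bundle of rank $c$ on a smooth projective variety $Y$, and let $1\leq q\leq c$. For general sections $s_0,\dots,s_q$ put
$$Z_q=\Big\{(y,[v])\in Y\times\Pin{q}\ :\ \sum v_is_i(y)=0\Big\}.$$
When the $s_i$ vary, the total space of this family is a vector bundle over $Y\times\Pin{q}$, so it is smooth and irreducible. Hence $Z_q$ is empty or smooth of codimension $c$, and it meets properly the inverse image of any given closed subset of $Y$. Its components are permuted transitively by monodromy, so they are numerically equivalent. Let $z$ be the hyperplane class of $\Pin{q}$. Since $[Z_q]=\sum c_{c-j}(E)z^j$, the class $z^i\cdot Z_q$ pushes forward to $c_{c-q+i}(E)$.

\begin{lemma}\label{polar}
Let $D$ be a divisor on $Y$ with $H^0(\Lambda^qE^*(D))\neq0$. Then for every nef product $W$
$$c_{c-q+1}(E)\cdot W\leq D\cdot c_{c-q}(E)\cdot W.$$
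In particular, let $B$ be nef and let $\omega_i\in H^0(E^*(b_iB))$, $1\leq i\leq c$, be generically independent, with $0<b_1\leq\dots\leq b_c$. Then
\begin{equation}\label{prod}
c_j(E)\cdot W\leq c^j\,b_{c-j+1}\cdots b_c\;B^j\cdot W .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta$ be a nonzero section of $\Lambda^qE^*(D)$ and put
$$\theta_i=(-1)^i\theta(s_0,\dots,\widehat{s_i},\dots,s_q)\in H^0(\cO_Y(D)).$$
On $Z_q$ we have $\theta_iv_j=\theta_jv_i$. So the quotients $\theta_i/v_i$ define a section of $\cO(D-z)$. This section is not identically zero on the irreducible total space, hence for general $s_i$ it vanishes on no component of $Z_q$. Therefore $(D-z)\cdot W\cdot Z_q\geq0$, which is the first claim. For \eqref{prod} apply it successively to $\omega_1\wedge\dots\wedge\omega_q$, for $q=c-j+1,\dots,c$.
\end{proof}

The last lemma is needed only in Section 5. It is of the same kind as the Hodge index inequalities for Chern classes in \cite{rt}.

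\begin{lemma}\label{chain}
Assume that $L$ is ample and that $N$ has rank $c<n$. For $1\leq e\leq c$,
$$c_e(N)\cdot L\cdot H^{n-e-1}\leq 2^{e-1}\,\frac{m_{e+1}}{m_e}\;c_{e-1}(N)\cdot L\cdot H^{n-e}.$$
\end{lemma}

\begin{proof}
We work on $Z_c\subset X\times\Pin{c}$. It is irreducible, because its components are numerically equivalent and it pushes forward to $[X]$. Put $A=z+\varepsilon H$ with $\varepsilon>0$, and
$$r_i=\frac{A^{i+1}\cdot L^{e-i}\cdot H^{n-e-1}}{A^{i}\cdot L^{e-i}\cdot H^{n-e}},\qquad 0\leq i\leq e-1.$$
Inequality \eqref{hodge} with $B=L$, $D=H$ and $W=A^{i-1}\cdot L^{e-i}\cdot H^{n-e-1}$ reads $r_i\leq 2r_{i-1}$. So $r_{e-1}\leq2^{e-1}r_0$. Clear denominators and let $\varepsilon\to0$.
\end{proof}

\section{Boundedness in $\Pin{2n}$}

In this section $X\subset\Pin{2n}$. We allow $X$ to be degenerate, so this covers all $r\leq 2n$. The self-intersection formula is
\begin{equation}\label{self}
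c_n(N)=d^2 .
\end{equation}
Fix affine coordinates $x=(x_1,\dots,x_{2n})$ on a chart which meets $X$.

\begin{prop}\label{graph}
Let $\varphi$ be a rational function on $X$ whose divisor of poles has degree at most $d$. There is a polynomial $G(x,t)$ of degree $O(1)$, not identically zero on $X\times\C$, such that $G(x,\varphi)=0$ on $X$.
\end{prop}

\begin{proof}
We may assume that $\varphi$ is not constant. Let $X'\to X$ be a smooth birational model on which $\varphi$ is a morphism to $\Pin{1}$. Let $A$ be the class of a fibre and put $B=H+A$. Then $B$ is base point free. Since $A^2=0$ and $A\cdot H^{n-1}\leq d$, we have $B^n\leq(n+1)d$.

Let $Y\subset\C^{2n+1}$ be the closure of the graph of $\varphi$. The map $(1:x:\varphi)$ is given by sections of $B$, so $\deg Y\leq B^n$. By Lemma \ref{eq} there are polynomials $G_0,\dots,G_n$ which vanish on $Y$ and have generically independent differentials along $Y$, with degrees
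$$a_0\leq\dots\leq a_n,\qquad a_0\cdots a_n=O(d).$$
Along $Y$ write $dG_i=\alpha_i+\beta_i\,dt$, where $\alpha_i$ is a combination of the $dx_j$. At a general point, a conormal vector of $Y$ with no $dt$ term is a conormal vector of $X$. These form a space of dimension $n$, so not all the $\beta_i$ vanish on $Y$. Let $k$ be the first index with $\beta_k\neq0$, and put
$$\omega_i=\alpha_i\quad(i<k),\qquad \omega_i=\beta_k\alpha_i-\beta_i\alpha_k\quad(i>k).$$
These are $n$ generically independent rational sections of $N^*$. The coefficients of $\omega_i$ are polynomials in $x$ and $\varphi$ of degree at most $2a_i-2$, and $dx_j$ is a section of $\Omega_{\Pin{2n}}(2)$. Hence $\omega_i$ gives an element of $H^0(X',N^*(2a_iB))$. By \eqref{self} and \eqref{prod},
$$d^2=c_n(N)\leq(2n)^n\Big(\prod_{i\neq k}a_i\Big)B^n=O(d^2/a_k).$$
So $a_k=O(1)$. Take $G=G_k$. It does not vanish on $X\times\C$, because $\partial G/\partial t$ does not vanish on $Y$.
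\end{proof}

To pass from curves to $X$ we extend pencils from a hyperplane section. Extension theorems of this type are due to Serrano \cite{se} and Paoletti \cite{pa}. We recall the standard vector bundle argument (see \cite{laz1}) in the form we need.

\begin{lemma}\label{ext}
Let $Y$ be a smooth projective variety of dimension $m\geq2$ and degree $d$. If a smooth hyperplane section $Y_1$ carries a linear pencil of degree $g<d/4$, then $Y$ carries a linear pencil of degree at most $2g$.
\end{lemma}

\begin{proof}
We may assume that the pencil has no fixed component. Let $A$ be its class and put $\cF=\ker(\cO_Y^2\to\cO_{Y_1}(A))$. This is a reflexive sheaf of rank two with $c_1=-H$ and $c_2\cdot H^{m-2}=g$. Thus $(c_1^2-4c_2)\cdot H^{m-2}>0$. By Bogomolov's inequality (\cite{hl}, Theorem 7.3.1), $\cF$ is not slope semistable. So it has a saturated subsheaf $\cO_Y(-D)$, where $D$ has degree $\delta<d/2$.

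The inclusion in $\cO_Y^2$ gives two sections of $\cO_Y(D)$. Suppose that they are linearly dependent. Then $\cO_Y(-D)$ lies in a constant summand $\cO_Y$ of $\cO_Y^2$. This summand meets $\cF$ in $\cO_Y(-Y_1)$, so $\delta\geq d$, a contradiction. Hence $D$ moves in a pencil. Finally, by the Hodge index theorem,
\[g=c_2(\cF)\cdot H^{m-2}\geq D\cdot(H-D)\cdot H^{m-2}\geq\delta-\delta^2/d\geq\delta/2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
a) We may assume that $D$ is effective, and regard $U=H^0(\cO_X(D))$ as a space of rational functions. Let $P$ be the space of restrictions to $X\times\C$ of the polynomials whose degree is at most the constant of Proposition \ref{graph}. Then $\dim P=O(1)$. The closed set
$$\{(\varphi,[G])\in U\times\mathbb P(P)\ :\ G(x,\varphi)=0\}$$
maps onto $U$ by Proposition \ref{graph}. Its fibres over $\mathbb P(P)$ are finite, since a nonzero polynomial over $\C(X)$ has finitely many roots. So $\dim U\leq\dim P\leq C$, where $C\geq1$ depends only on $n$.

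b) Let $D$ move in a pencil and have degree $\delta$. Put $j=\lfloor d/\delta\rfloor$. By a) we get $d/\delta<j+1\leq h^0(\cO_X(jD))\leq C$.

c) Let $X_1$ be a smooth curve section, of gonality $g$. By Bertini's theorem it belongs to a chain of smooth linear sections $X_1\subset X_2\subset\dots\subset X_n=X$. If $g<d/2^n$, we can apply Lemma \ref{ext} $n-1$ times, and obtain on $X$ a pencil of degree at most $2^{n-1}g$. By b), in all cases $g\geq d/(2^nC)$.

The last assertion follows, because smooth subvarieties of bounded degree in $\Pin{2n}$ form finitely many families.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cot}]
Apply Lemma \ref{eq} to $X$, and let $a_1\leq\dots\leq a_n$ be the degrees. The differentials of the equations are sections of $N^*(a_i)$. So \eqref{prod} gives
$$c_j(N)\cdot H^{n-j}=O(d^2/a_1)\qquad(j<n).$$
Let $\zeta$ be the tautological class on the bundle $\mathbb P(\Omega_X(2))$ of rank one quotients. It is nef, and $\zeta^{n-1+j}$ pushes forward to the term of degree $j$ in
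$$1/c(T_X(-2))=c(N(-2))/c(T_{\Pin{2n}}(-2)).$$
This term is $c_j(N)$ plus a combination of the classes $c_i(N)\cdot H^{j-i}$, $i<j$, with coefficients depending only on $n$. By \eqref{self},
$$\zeta^{2n-1}=d^2+O(d^2/a_1),\qquad \zeta^{2n-2}\cdot H=O(d^2/a_1).$$
If $a_1$ is large, then $\zeta-2H$ is big by Theorem \ref{siu}. This is the tautological class of $\Omega_X$.
\end{proof}

\section{$n$-Folds on a Variety of Fixed Degree}

From now on $n\geq3$, $M$ is $\Pin{2n-1}$ or $Q_{2n-1}$, $h=\deg M$ and $K_M=-\iota H$. The normal bundle $N$ of $X$ in $M$ has rank $c=n-1$. We have $L=K+\iota H$ with $\iota\geq n+2$, and $K+(n+1)H$ is nef, so $L-H$ is nef. The rational cohomology of $M$ is generated by $H$, so numerically
\begin{equation}\label{selfM}
c_c(N)=\frac dh\,H^{n-1}.
\end{equation}

We consider a sequence of smooth $n$-folds $X\subset M$ with $d\to\infty$. The symbols $O$ and $o$, and the word \emph{bounded}, now refer to this sequence.

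By Lemma \ref{eq} there are forms $g_1,\dots,g_c$ vanishing on $X$ whose differentials generically span $N^*$, with degrees $a_1\leq\dots\leq a_c$ and $a_1\cdots a_c=O(d)$. (If $M$ is a quadric we discard one of the $c+1$ equations.) By B\'ezout's theorem $a_c\to\infty$. Passing to a subsequence we may assume that
$$a_1,\dots,a_k\ \text{are constant},\qquad a_{k+1}\to\infty ,$$
for some $0\leq k<c$. We put $e=c-k$. Let $V$ be the component of $\{g_1=\dots=g_k=0\}\subset M$ which contains $X$. It has bounded degree and dimension $n+e$, and it is smooth at a general point of $X$.

Call a nef divisor $B$ on a smooth birational model of $X$ \emph{bounded} if $B\cdot H^{n-1}=O(d)$. By Theorem \ref{siu}, $CH-B$ is then pseudoeffective for a constant $C$. So \eqref{prod} shows that, for a product $W$ of bounded nef divisors and any nef divisor $D$ on $X$,
\begin{equation}\label{small}
c_j(N)\cdot W\cdot D=\begin{cases}o(d)\,H^{n-1}\cdot D&\text{if }j<e,\\ O(d)\,H^{n-1}\cdot D&\text{if }j=e.\end{cases}
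\end{equation}

\begin{prop}\label{key}
Put $\lambda=c_e(N)\cdot H^{k+1}/d$. Then $\lambda/d$ is bounded above and below by positive constants. Moreover, uniformly for nef divisors $D$ on $X$,
$$c_e(N)\cdot H^k\cdot D=(\lambda+o(d))\,H^{n-1}\cdot D .$$
\end{prop}

\begin{proof}
For $k=0$ this is \eqref{selfM}, so let $k\geq1$. We shall intersect a cycle of class $c_e(N)$ with a translate of $V$ and let the translation tend to the identity, in the spirit of the connectedness theorem of Fulton and Hansen \cite{fh}.

\smallskip
\emph{Step 1. A birational model.}
Let $\nu:V^\nu\to V$ be the normalization. Since $X$ is normal and not contained in $\operatorname{Sing}V$, its inclusion lifts to $V^\nu$. Choose closed sets $\Sigma_1=\operatorname{Sing}V\supset\Sigma_2\supset\cdots$ such that
\begin{itemize}
\item $\Sigma_j\setminus\Sigma_{j+1}$ is empty or smooth of pure codimension $j$ in $V$;
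\item over $V\setminus\Sigma_2$ the variety $V^\nu$ is smooth, and the reduced inverse image of $\Sigma_1$ is \'etale over $\Sigma_1$.
\end{itemize}
As $V$ moves in a bounded family, by noetherian induction we can do this so that the ideals of all the $\Sigma_j$ are generated by forms of a fixed degree $b$.

Let $X'\to X$ be a smooth birational model with two properties. First, the image $Q$ of the map $(dg_1,\dots,dg_k):N\to\bigoplus_{i\leq k}\cO(a_i)$ is locally free. Second, the forms of degree $b$ through $\Sigma_j$ cut a linear system with base point free moving part $A_j$. The bundle $Q$ has rank $k$ and is globally generated. We have $c_1(Q)=(a_1+\dots+a_k)H-\Delta$, where $\Delta$ is the divisor of the determinant of $Q\to\bigoplus\cO(a_i)$. So $c_1(Q)$ and $B=bH+\sum A_j$ are bounded nef divisors.

The kernel of $N\to Q$ has rank $e$ and total Chern class $c(N)/c(Q)$. Hence
\begin{equation}\label{split}
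c_c(N)=c_e(N)\,c_k(Q)+\sum_{j<e}(-1)^{e-j}c_j(N)\,s_{e-j}(Q)\,c_k(Q).
\end{equation}
By \eqref{schur}, \eqref{selfM} and \eqref{small},
\begin{equation}\label{ED}
c_e(N)\cdot c_k(Q)\cdot D=\Big(\frac dh+o(d)\Big)H^{n-1}\cdot D .
\end{equation}
Taking $D=H$ and using \eqref{schur} we get $d=O(\lambda)$. Also $\lambda=O(d)$ by \eqref{small}.

\smallskip
\emph{Step 2. The bad divisor.}
Call a point of $X'$ \emph{good} if its image in $V^\nu$ is a smooth point at which $\nu$ is an immersion. This is an open condition, and it holds outside $\Delta$. Near a good point $X'$ maps into a smooth branch of $V$. There $Q$ is the normal bundle of that branch, since both are locally free quotients of $N$ and they agree generically.

Let $\Delta'\leq\Delta$ be the part, with multiplicities, consisting of the components which are exceptional over $X$ or contain no good point. We claim that
\begin{equation}\label{bad}
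c_e(N)\cdot c_k(Q)\cdot\Delta'=o(d^2).
\end{equation}
If $0\leq\Delta''\leq\Delta$, then $(a_1+\dots+a_k)H-\Delta''$ is effective. So \eqref{small} gives
\begin{equation}\label{smallD}
c_j(N)\cdot W\cdot\Delta''=o(d^2)\qquad(j<e)
\end{equation}
for products $W$ of bounded nef divisors. The class $c_c(N)$ has degree zero on exceptional divisors. So \eqref{split}, \eqref{schur} and \eqref{smallD} prove the claim for the exceptional part of $\Delta'$.

Let $T$ be any other component of $\Delta'$, and let $x\in X$ be a general point of $T$. Then $x\in\Sigma_j\setminus\Sigma_{j+1}$ for some $j\geq1$, and $\Sigma_j$ has codimension $k+j$ in $M$ at $x$. Let $f$ range over the forms of degree $b$ through $\Sigma_j$. There are two cases.

If $T_xX\subset T_x\Sigma_j$, then the $df$ are sections of $N^*(bH)|_T$ which span a space of dimension $k+j\geq k+1$ at $x$.

If $T_xX\not\subset T_x\Sigma_j$, then $j\geq2$. For if $j=1$, the image of $d\nu$ would contain $T_xX+T_x\Sigma_1$, which has dimension $\dim V$, and $x$ would be good. Let $f'\in H^0(A_j)$ be the moving part of $f$. Some form $f_0$ vanishes on $X$ to order one along $T$, so $f_0'$ does not vanish on $T$. The expressions $f_0'\,df-f'\,df_0$ annihilate $T_xX$. They are sections of $N^*(bH+A_j)|_T$ which span a space of dimension $k+j-1\geq k+1$ at $x$.

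In both cases $(\Lambda^{k+1}N^*)((k+1)B)$ has a nonzero section on $T$. Lemma \ref{polar} on a resolution of $T$, together with \eqref{schur}, gives
$$c_e(N)\cdot c_k(Q)\cdot T\leq(k+1)\,c_{e-1}(N)\cdot B\cdot c_1(Q)^k\cdot T.$$
Sum with multiplicities and use \eqref{smallD}. This proves \eqref{bad}.

\smallskip
\emph{Step 3. A family of curves.}
Let $Z=Z_k\subset X'\times\Pin{k}$ be the locus of \ref{loci} for the bundle $N$. It is smooth of dimension $k+1$ and pushes forward to $c_e(N)$. Write $x:Z\to M$ for the natural map.

Vector fields on $M$ generate $Q$. So a general vector field $\xi$, as a section of $Q$ on $Z$, vanishes transversally along a smooth curve $E$, which pushes forward to $c_e(N)\,c_k(Q)$. By generality no component of $E$ lies over $\Delta$, the curve $E$ avoids the singular points of the support of $\Delta$, and its points outside $\Delta'$ are good.

Regard $\xi$ as a matrix. Put $\gamma(t)=1+t\xi$ if $M$ is a projective space, and $\gamma(t)=(1+t\xi/2)(1-t\xi/2)^{-1}$ if $M$ is a quadric. This is a rational curve of bounded degree in $\operatorname{Aut}^0(M)$, with tangent vector $\xi$ at the identity, and it passes through a general element of the group.

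By Kleiman's theorem, for general $t$ the set
$$C_t=\{p\in Z:\gamma(t)x(p)\in V\}$$
is a reduced curve whose class is a positive multiple of $H^k\cdot Z$. For a component $Z'$ of $Z$, the set of pairs $(p,g)\in Z'\times\operatorname{Aut}^0(M)$ with $g\,x(p)\in V$ is irreducible, because stabilizers are connected. So the components of $C_t\cap Z'$ are numerically equivalent. The components of $Z$ are numerically equivalent too. Thus every component of $C_t$ pushes forward to a positive multiple of $c_e(N)\cdot H^k$.

Near a point of $E\times\{0\}$ not lying over $\Delta$, the equations
\begin{equation}\label{gam}
t^{-1}g_i(\gamma(t)x(p))=0,\qquad 1\leq i\leq k,
\end{equation}
define a smooth surface in $Z\times\Pin{1}$ which meets $\{t=0\}$ transversally along $E$. Let $\Gamma$ be the normalization of the Zariski closure of all these germs. It may be disconnected. The curve $E$ lifts to $\Gamma$, and the fibre over $t=0$ is $F=E+R$, where $R$ is effective and has no component in common with $E$. A general fibre consists of components of $C_t$.

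We use Mumford's intersection product on the normal surface $\Gamma$. It is computed on a resolution, where each divisor is replaced by its pull-back orthogonal to the exceptional curves. This pull-back preserves effectivity. We claim that
\begin{equation}\label{E2}
-E^2=R\cdot E\leq2\,\Delta'\cdot E=o(d^2).
\end{equation}

At a point of $E$ outside $\Delta'$, replace the $g_i$ in \eqref{gam} by local equations of the smooth branch of $V$. This shows that $\Gamma$ is smooth there, with $F=E$. So $R$ does not pass through such a point.

At a point $p_0\in E$ over $\Delta'$, take coordinates $(w,y)\in\C\times\C^k$ on $Z$, where $y$ is the section $\xi$ in a local frame of $Q$. The $g_i$ vanish on $X$, so \eqref{gam} takes the form
$$\Phi(w,y)\,y+t\,\psi(w,y,t)=0,$$
where $\det\Phi$ is a local equation of $\Delta$, hence of $\Delta'$. Put $\delta(w)=\det\Phi(w,0)$ and substitute $y=\delta y'$, $t=\delta^2u$. Multiply by the adjugate of $\Phi(w,0)$ and divide by $\delta^2$. We obtain holomorphic equations
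$$y'+O(|y'|^2)+O(|u|)=0.$$
By the implicit function theorem they have a solution $y'(w,u)$ with $y'(w,0)=0$. This gives a holomorphic map $\rho:(\C^2,0)\to(\Gamma,p_0)$. It maps $\{u=0\}$ isomorphically onto $E$ and is a local isomorphism at the points $(w,0)$ with $w\neq0$. Moreover $\rho^*F=\operatorname{div}(\delta^2u)$.

Blow up points over the origin until $\rho$ lifts to the resolution of $\Gamma$. On this blow-up, the pull-back of the Mumford pull-back of $R$ has degree zero on every curve over the origin. So it comes from an effective $\mathbb Q$-divisor $R'$ on $(\C^2,0)$. We have $R'\leq\operatorname{div}(\delta^2u)$, and $R'$ does not contain $\{u=0\}$. Hence the contribution of $p_0$ to $R\cdot E$ is $R'\cdot\{u=0\}\leq2\operatorname{ord}_0\delta$. Summing over $p_0$ and using \eqref{bad} we get \eqref{E2}.

\smallskip
\emph{Step 4. Conclusion.}
Put $\mu=c_e(N)\cdot H^k\cdot D/(\lambda d)\geq0$ and $D_0=D-\mu H$. By Step 3, on each component of $\Gamma$ we have $H\cdot F>0$ and
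$$F^2=E\cdot F=D_0\cdot F=0.$$
By the Hodge index theorem the intersection form is negative semidefinite on the classes which are orthogonal to $F$ on each component. Therefore $(D_0\cdot E)^2\leq(-E^2)(-D_0^2)$.

The images of the components of $\Gamma$ are irreducible components of an intersection of $k$ divisors in $Z\times\Pin{1}$, of classes $a_iH+O(1)F$. These classes are base point free, so B\'ezout's inequality gives
$$D\cdot H\cdot\Gamma=O(D\cdot H^k\cdot Z)=O(\mu d^2).$$
Since $D$ and $H$ are nef, $-D_0^2\leq2\mu\,D\cdot H\cdot\Gamma=O(\mu^2d^2)$. With \eqref{E2} this yields $D\cdot E-\mu H\cdot E=o(d^2)\,\mu$. By \eqref{ED} we obtain $\mu=(1+o(1))H^{n-1}\cdot D/d$, which is the claim.
\end{proof}

\begin{cor}\label{eone}
If $e=1$, then $X$ is of general type for $d\gg0$.
\end{cor}

\begin{proof}
Put $D=L/\lambda-H$ and $x_j=D^j\cdot H^{n-j}/d$. Then $x_1=0$, and $x_2\to0$ by Proposition \ref{key} applied to $L$. The double point class $(d-n-2)H-K$ is base point free \cite{bm}, the class $L$ is nef, and $d=O(\lambda)$. So $CH+D$ and $CH-D$ are nef for a constant $C>0$.

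Suppose that $3\leq j\leq n$ and $x_1,\dots,x_{j-1}\to0$. For the nef products $W_\pm=(CH+D)^{j-3}\cdot(CH\pm D)\cdot H^{n-j}$ we have
$$H^2\cdot W_\pm=(C^{j-2}+o(1))d,\quad D\cdot H\cdot W_\pm=o(d),\quad D^2\cdot W_\pm=(\pm x_j+o(1))d.$$
The Hodge index theorem gives $\pm x_j\leq o(1)$, so $x_j\to0$. It follows that $m_j=(1+o(1))\lambda^jd$ for all $j$. Hence $m_n/m_{n-1}\to\infty$, and $K=L-\iota H$ is big by Theorem \ref{siu}.
\end{proof}

\section{Scrolls and Quadric Bundles in $\Pin{2n-1}$ and $Q_{2n-1}$}

We keep the sequence and the notation of Section 4.

\begin{lemma}\label{base}
Fix $1\leq y<n$. Suppose that for each $X$ in the sequence a class $K+\tau H$, with $\tau\geq0$, is pulled back from a variety of dimension at most $y$. Then $2\leq e\leq y-1$.
\end{lemma}

\begin{proof}
The fibres cover $X$ by curves on which $K+\tau H$ has degree zero. So $X$ is not of general type, and $e\geq2$ by Corollary \ref{eone}. Also $\tau\leq n+1$, since $K+(n+1)H$ is nef.

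The numbers $m_j$ are nondecreasing, because $L-H$ is nef. So the relation $(L-(\iota-\tau)H)^{y+1}=0$ gives $m_{y+1}=O(m_y)$. The ratios $m_{j+1}/m_j$ are nonincreasing by the Hodge index theorem. If $e\geq y$, then Lemma \ref{chain} and \eqref{small} give
$$c_e(N)\cdot H^k\cdot L=O\big(c_{e-1}(N)\cdot H^{k+1}\cdot L\big)=o(d)\,m_1 .$$
This contradicts Proposition \ref{key} for $D=L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibr}]
Suppose that there is a sequence with $d\to\infty$. In case a), Lemma \ref{base} with $y=2$ is already a contradiction.

In case b) write $\pi:X=\mathbb P(\cE)\to Y$. The bundle $\cE$ is ample of rank $n-2$, and it is generated by the linear forms. The class $K+(n-2)H$ comes from $Y$. So Lemma \ref{base} gives $e=2$ and $k=n-3$. In particular $m_1=o(d^2)$ by \eqref{small}.

Put $\sigma=\pi^*c_1(\cE)$, which is nef, and $t=\sigma\cdot H^{n-1}/d$. Pushing forward to $Y$ we find
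$$(t-1)d=(\sigma-H)\cdot H^{n-1}=c_1(\cE)\,c_2(\cE)-c_3(\cE).$$
The right hand side is a Schur polynomial of an ample bundle of rank at least two. So it is positive by the theorem of Fulton and Lazarsfeld (\cite{laz2}, Theorem 8.3.9), and $t>1$.

We first show that $t\to1$. The relative Euler sequence gives
$$\operatorname{ch}_2(T_X)=\tfrac{n-2}{2}H^2-H\cdot\sigma+(\text{a class from }Y).$$
The class $\operatorname{ch}_2(T_M)$ is a constant multiple of $H^2$, and $L-\beta H$ comes from $Y$, where $\beta=\iota-n+2>0$. Since $c_2(N)=L^2/2-\operatorname{ch}_2(N)$, we obtain
$$c_2(N)=\alpha H^2+\beta H\cdot L-H\cdot\sigma+\pi^*\eta ,$$
where $\alpha$ is a constant and $\eta$ is a class of codimension two on $Y$.

Multiply this equality by $H^{n-3}\cdot(\sigma-H)$. The last term contributes zero, because $\pi_*H^{n-3}=1$ and $\pi_*H^{n-2}=c_1(\cE)$. We have $\sigma^2\cdot H^{n-2}\geq0$, and $L\cdot\sigma\cdot H^{n-2}\leq2t\,m_1$ by \eqref{hodge}. Hence
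$$c_2(N)\cdot H^{n-3}\cdot(\sigma-H)\leq O(td)+2\beta t\,m_1=o(td^2).$$
By Proposition \ref{key} the left hand side equals $(t-1)\lambda d+o(td^2)$. As $d=O(\lambda)$, we get $t-1=o(t)$. So $t\to1$.

Now let $X_1$ be the curve section cut by $n-1$ general linear forms. As sections of $\cE$ they span a space of dimension at least $n-3$ at every point of $Y$, since the locus where this fails has expected codimension six. On $X_1$ they lie in the bundle $\mathcal K=\ker(\pi^*\cE\to\cO_X(1))$, which has rank $n-3$. So they generate $\mathcal K|_{X_1}$. Therefore $\det\mathcal K|_{X_1}$ is a base point free line bundle of positive degree $(t-1)d$. The gonality of $X_1$ is then at most $(t-1)d=o(d)$. Since $X\subset\Pin{2n}$, this contradicts Theorem \ref{main}.
\end{proof}

\end{document}
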